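\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
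\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\textbf{The Hasse principle for almost all K3 surfaces in pencils of Markoff type}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ghosh and Sarnak proved the integral Hasse principle for almost all level sets of the Markoff cubic. We prove an analogue for rational points on Wehler K3 surfaces. Fix $F=ax^2y^2z^2+b(x^2y^2+y^2z^2+z^2x^2)+d(x^2+y^2+z^2)$ with $abd(ad-b^2)\neq0$. For almost all $k\in\Q$, if the K3 surface $F=k$ is everywhere locally soluble, then its rational points are Zariski dense and not thin. The same argument gives the Hasse principle in pencils of genus one fibrations whose bad fibres have arbitrarily large degree. We use the recent $2$-converse theorem for elliptic curves, but not Schinzel's hypothesis.
\end{abstract}

\section{Introduction}
Let $X$ be a smooth projective variety over $\Q$, with space of adelic points $X(\mathbf{A}_\Q)$. The \textit{Hasse principle} holds for $X$ if
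$$X(\mathbf{A}_\Q)\neq\emptyset\ \Longrightarrow\ X(\Q)\neq\emptyset.$$
Global reciprocity confines $X(\Q)$ to the subset $X(\mathbf{A}_\Q)^{\mathrm{Br}}$ orthogonal to the Brauer group. When this subset is empty, one speaks of a \textbf{Brauer--Manin obstruction}. For K3 surfaces no other obstruction is expected.

\begin{conjecture}[Skorobogatov \cite{Sko09}]\label{conj}
A K3 surface $X$ over $\Q$ with $X(\mathbf{A}_\Q)^{\mathrm{Br}}\neq\emptyset$ has a rational point.
\end{conjecture}

The affine counterparts of K3 surfaces include the \textbf{Markoff surfaces}
$$x^2+y^2+z^2-xyz=k.$$
Ghosh and Sarnak \cite{GS22} showed that the integral Hasse principle fails for infinitely many $k$, and that it holds for almost all $k$. The role of the Brauer group in these failures was studied in \cite{LM20} and \cite{CTWX20}.

Fuchs, Litman, Silverman and Tran \cite{FLST22} introduced \textbf{Markoff-type K3 surfaces}: surfaces of degree $(2,2,2)$ in $(\Pbb^1)^3$ with the symmetries of the Markoff equation. Dao \cite{Dao23} found integral Brauer--Manin obstructions in three pencils of them, all of the shape
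\begin{equation}\label{eq:F}
F(x,y,z):=ax^2y^2z^2+b(x^2y^2+y^2z^2+z^2x^2)+d(x^2+y^2+z^2)=k.
\end{equation}
They correspond to $(a,b,d)=(-4,0,1)$, $(16,-4,1)$ and $(-16,4,1)$, and we denote the forms by $F_1$, $F_2$ and $F_3$. Only the third pencil has smooth members. Dao asked in \cite[Section 5.3]{Dao23} whether the affine surfaces in question have rational points. In \cite{Dao25} he proved Zariski density for a family of Markoff-type K3 surfaces.

Our main result is a K3 version of the ``almost all'' theorem of Ghosh and Sarnak. Let $U_k\subset\Abb^3$ be the surface \eqref{eq:F} and $W_k$ its closure in $(\Pbb^1)^3$. We order rational numbers by the height $H(m/n)=\max(|m|,|n|)$, and \textit{almost all} means outside a set of density zero.

\begin{theorem}\label{thm:main}
Let $a,b,d\in\Z$ with $abd(ad-b^2)\neq0$. Then $W_k(\mathbf{A}_\Q)\neq\emptyset$ for a positive proportion of $k\in\Q$. For almost all $k\in\Q$,
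$$W_k(\mathbf{A}_\Q)\neq\emptyset\ \Longrightarrow\ W_k(\Q)\text{ is Zariski dense and not thin}.$$
In particular, Conjecture \ref{conj} holds for almost all members of each such pencil.
\end{theorem}

Regarding Dao's question, we obtain the following.

\begin{theorem}\label{thm:three}
Rational points are Zariski dense on the affine surface $F_3=k$ for almost all $k\in\Q$. They are Zariski dense on $F_1=k$ and on $F_2=k$ for every nonzero integer $k$.
\end{theorem}

Theorem \ref{thm:main} comes from a statement about genus one fibrations of any degree. Let $A,B,C\in\Z[z]$ have the same degree $g\ge2$ and leading coefficients $a,b,d$. Assume that $AB$ is separable and that $ad\neq b^2$. We now write, more generally,
\begin{equation}\label{eq:gen}
U_k:\quad A(z)x^2y^2+B(z)(x^2+y^2)+C(z)=k.
\end{equation}
Equation \eqref{eq:F} is the case $A=az^2+b$, $B=bz^2+d$, $C=dz^2$. We call $U_k$ \textit{locally soluble} if it has a smooth point over every completion of $\Q$.

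\begin{theorem}\label{thm:gen}
For almost all $k\in\Q$, if the surface \eqref{eq:gen} is locally soluble, then there are at least $\log H(k)$ values $t\in\Q$ such that:
\begin{enumerate}
\item[(1)] the fibre $z=t$ is an everywhere locally soluble curve of genus one, and the $2^\infty$-Selmer group of its Jacobian has corank one;
\item[(2)] this fibre has infinitely many rational points.
\end{enumerate}
\end{theorem}

To pass from (1) to (2) we use the following result.

\begin{theorem}[OpenAI \cite{OA26}; see also {\cite[Section 1]{CTS26}}]\label{thm:conv}
Let $E/\Q$ be an elliptic curve with a rational point of order $2$. If its $2^\infty$-Selmer group has corank at most one, then the rank of $E(\Q)$ equals this corank and $\Sh(E)$ is finite.
\end{theorem}

Since \cite{OA26} is a recent preprint, we note that it enters only in the last step of Proposition \ref{prop:min}. There it could be replaced by the finiteness of Tate--Shafarevich groups. Theorem \ref{thm:gen}(1) and the statements on $F_1$ and $F_2$ do not depend on it.

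The strategy of looking for a locally soluble fibre with the smallest possible Selmer group is due to Swinnerton-Dyer. It was developed in \cite{CSS98}, \cite{BSD01} and \cite{Wit07}, assuming Schinzel's hypothesis and the finiteness of $\Sh$. The closest work to ours is that of Colliot-Th\'el\`ene and Skorobogatov \cite{CTS26}, who deduce from Theorem \ref{thm:conv} the first unconditional cases of the Hasse principle for K3 surfaces. They treat certain Kummer surfaces, where Dirichlet's theorem suffices. They also treat fibrations that satisfy Condition (D) of \cite{CSS98} and have all singular fibres over rational points. In that case the theorem of Green, Tao and Ziegler replaces Schinzel's hypothesis, as in \cite{HSW14}.

For \eqref{eq:F}, the singular fibres lie over the zeros of polynomials of degrees $2,2,2,4$, and the last two are almost always irreducible. The required case of Schinzel's hypothesis is open. The averaging results of \cite{SS23}, \cite{BST22} and \cite{FS26} concern random polynomials, whereas here $A$ and $B$ are fixed and only $k$ varies.

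We therefore do not ask $A(t)$ and $B(t)$ to be prime. We only ask that they have boundedly many prime factors, and we cancel the Selmer classes that these create with auxiliary primes chosen \textit{after} $t$. For fixed $t$, the other two bad factors are linear forms in the numerator and denominator of $k$. Leng's bounds for Gowers norms \cite{Len23} then allow us to estimate a variance over $k$. Changing local conditions one prime at a time follows Mazur and Rubin \cite{MR10}. Descent was combined with linear equations in primes by Koymans and Pagano \cite{KP24}.

Section 2 collects background on the surfaces and on primes. Section 3 studies the Selmer groups of the fibres. In Section 4 we prove Theorem \ref{thm:gen}. In Section 5 we deduce Theorems \ref{thm:main} and \ref{thm:three}, and we say what remains open.

\medskip
\textbf{Notation.} The letter $w$ denotes a place of $\Q$, and $p,q,r,\ell$ denote primes. We put $H_w=\Q_w^\times/\Q_w^{\times2}$, and $O_p\subset H_p$ is the subgroup of classes of units. A class outside $O_p$ is \textit{ramified}. Dimensions are taken over $\mathbb{F}_2$, and $\omega(n)$ is the number of prime factors of $n$. For the fundamental lemma of sieve theory and the large sieve we refer to \cite[Chapters 6 and 7]{IK04}.

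\section{Background}

\subsection{The surfaces and their fibres}
The surface \eqref{eq:gen} is geometrically integral. So if it has a smooth $\Q_w$-point, its $\Q_w$-points are Zariski dense. The pencil has a smooth proper model over a dense open subset of the $k$-line. Hence, outside a finite set of $k\in\Q_w$, the existence of a smooth $\Q_w$-point is a locally constant condition on $k$.

Put $R=C-B^2/A$. This rational function is nonconstant, since it has poles at the zeros of $A$. To the fibre $z=t$ of $U_k$ we attach
$$\eta=-A(t)B(t),\qquad \lambda=\frac{A(t)(C(t)-k)}{B(t)^2},\qquad\text{so that}\qquad 1-\lambda=\frac{A(t)(k-R(t))}{B(t)^2}.$$
The pair $(k,t)$ is \textit{regular} if $\eta\neq0$ and $\lambda\neq0,1$. In that case, consider the elliptic curve
$$E_\lambda:\quad \zeta^2=\xi(\xi-1)(\xi-\lambda)$$
over the ground field $K$. Let $\kappa:E_\lambda(K)\to K^\times/K^{\times2}$ be the homomorphism with $\kappa(\xi,\zeta)=\xi$ for $\xi\neq0$ and $\kappa(0,0)=\lambda$.

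\begin{lemma}\label{lem:fibre}
For a regular pair, the fibre $z=t$ is a curve of genus one with a map of degree two to $E_\lambda$. A point of $E_\lambda(K)$ outside $E_\lambda[2]$ lifts to a $K$-point of the fibre if and only if its image under $\kappa$ is $\eta$.
\end{lemma}

\begin{proof}
Put $c=-A(t)/B(t)$, $\xi=cx^2$ and $\xi'=cy^2$. The fibre has equation $(1-\xi)(1-\xi')=1-\lambda$, that is, $\xi'=(\xi-\lambda)/(\xi-1)$. The map is given by $\zeta=cxy(\xi-1)$. It is the unramified cover obtained by adjoining $\sqrt{\xi/c}$.
\end{proof}

\subsection{Linear forms in primes}
Let $\vartheta(x)=\log x$ if $x$ is prime, and $\vartheta(x)=0$ otherwise. Let
$$\Lambda_Q(x)=\prod_{r<Q}\frac{r}{r-1}\,\mathbf{1}_{r\nmid x}.$$
Both functions are taken to be zero at non-integers. With $Q=\exp((\log X)^{1/10})$ one has
\begin{equation}\label{eq:leng}
\|\vartheta-\Lambda_Q\|_{U^5[X]}\ll_\nu(\log X)^{-\nu}\qquad\text{for every }\nu>0.
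\end{equation}
This is Leng's estimate \cite{Len23} for the von Mangoldt function minus its Siegel model, combined with \cite[Theorem 2.5]{TT21} and Siegel's theorem. Proper prime powers contribute negligibly.

\begin{lemma}\label{lem:GT}
Fix $\nu_0$ and put $X=M(\log M)^{\nu_0}$. Suppose we are given:
\begin{itemize}
\item linear forms $\psi_1,\dots,\psi_4$ in $m,n$, with rational coefficients of height at most $(\log M)^{\nu_0}$, such that $m,n,\psi_1,\dots,\psi_4$ are pairwise non-proportional;
\item functions $f_1,\dots,f_4$ of size $O(\log M)$ supported on $\Z\cap[1,X]$, with $f_1=\vartheta-\Lambda_Q$ on that set;
\item a bounded function $J(m,n)$, periodic with period at most $(\log M)^{\nu_0}$.
\end{itemize}
Then for every interval $I\subset[-M,M]$ and every $\nu>0$,
$$\sum_{1\le n\le M}\Big|\sum_{m\in I}J(m,n)\prod_{i=1}^4f_i(\psi_i(m,n))\Big|\ll_{\nu_0,\nu}M^2(\log M)^{-\nu}.$$
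\end{lemma}

\begin{proof}
Split into residue classes on which $J$ is constant, and absorb the absolute values into a function of $n$. It remains to bound $\sum f(m)f'(n)\prod_i f_i(\psi_i(m,n))$, with $f,f'$ bounded and supported in $[-M,M]$.

Take a prime $P\asymp M(\log M)^{\nu_1}$, with $\nu_1$ large in terms of $\nu_0$. For $|m|,|n|\le M$ and $1\le x\le X$, the congruence $\psi_i(m,n)\equiv x \pmod P$ forces equality. So the sum may be taken over $(\Z/P\Z)^2$, where the six forms are still pairwise independent. The generalised von Neumann inequality (see \cite{GT10}) bounds it by $O(P^2(\log M)^3\|f_1\|_{U^5(\Z/P\Z)})$. We have lost only a fixed power of $\log M$, so \eqref{eq:leng} gives the result.
\end{proof}

\section{The Selmer groups of the fibres}

\subsection{Selmer structures}
A \textit{structure} is a family $\cL$ of subgroups $\cL_w\subset H_w$ with $\cL_p=O_p$ for all but finitely many $p$. Let $\cL_w^\perp$ be the orthogonal complement for the Hilbert symbol. Let $S(\cL)$ be the group of classes in $\Q^\times/\Q^{\times2}$ that lie in every $\cL_w$, and define $S^\perp(\cL)$ in the same way with the $\cL_w^\perp$. Then
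\begin{equation}\label{eq:euler}
\dim S(\cL)-\dim S^\perp(\cL)=\sum_w\Big(\dim\cL_w-\tfrac12\dim H_w\Big).
\end{equation}
Indeed, let $\Sigma$ be a large finite set of places. The $\Sigma$-units modulo squares form a subspace of $\bigoplus_{w\in\Sigma}H_w$ of half its dimension, and it is isotropic by Hilbert reciprocity. So it is its own orthogonal complement, and \eqref{eq:euler} follows by linear algebra.

\begin{lemma}\label{lem:moves}
Let $p$ be an odd prime with $\cL_p=O_p$.
\begin{enumerate}
\item[(i)] If some element of $S^\perp$ is a non-square at $p$, then replacing $\cL_p$ by $H_p$ lowers $\dim S^\perp$ by one and does not change $S$.
\item[(ii)] If some element of $S$ is a non-square at $p$, then replacing $\cL_p$ by $\{1\}$ lowers $\dim S$ by one and does not change $S^\perp$.
\item[(iii)] If $S$ and $S^\perp$ are trivial, there is a ramified class $\lambda_p\in H_p$ such that both stay trivial when $\cL_p$ is replaced by $\langle\lambda_p\rangle$.
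\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from \eqref{eq:euler}. For (iii), first replace $\cL_p$ by $H_p$. Then $S^\perp$ is still trivial, so $S=\langle h\rangle$ with $h$ ramified at $p$. Let $\lambda_p$ be the other ramified class of $H_p$. With the condition $\langle\lambda_p\rangle$ the group $S$ is trivial, and so is $S^\perp$ by \eqref{eq:euler}.
\end{proof}

\subsection{Local images}
For $\lambda\in\Q_w\setminus\{0,1\}$ put $\cL_w(\lambda)=\kappa(E_\lambda(\Q_w))$. A given class lies in this group exactly when a certain smooth projective curve has a $\Q_w$-point. Hence $\cL_w(\lambda)$ is locally constant in $\lambda$.

\begin{lemma}\label{lem:local}
We always have $\lambda\in\cL_w(\lambda)$ and $1-\lambda\in\cL_w(\lambda)^\perp$. For an odd prime $p$:
\begin{enumerate}
\item[(a)] if $\lambda$ and $1-\lambda$ are units, then $\cL_p(\lambda)=O_p$;
\item[(b)] if $\ord_p\lambda>0$, then $\cL_p(\lambda)=H_p$, unless $\ord_p\lambda$ is even and $p\equiv3\pmod 4$, in which case $\cL_p(\lambda)=O_p$;
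\item[(c)] if $\ord_p(1-\lambda)>0$, then $\cL_p(\lambda)=\{1\}$;
\item[(d)] if $\ord_p\lambda=-1$, then $\cL_p(\lambda)=\langle\lambda\rangle$;
\item[(e)] if $\ord_p\lambda\le-2$ and $-\lambda$ is a square, then $\cL_p(\lambda)=H_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $2$-torsion has image $\langle\lambda\rangle$, and $(\lambda,1-\lambda)_w=1$. At any other point, $\xi'=(\xi-\lambda)/(\xi-1)$ has the same class as $\xi$. Therefore
$$(\xi,1-\lambda)_w=(\xi,1-\xi)_w(\xi',1-\xi')_w=1.$$
This proves the first assertion. It implies (d), because there $\lambda$ and $1-\lambda$ are both non-squares. Part (a) is the standard description at a prime of good reduction. For the other parts, write $f(\xi)=\xi(\xi-1)(\xi-\lambda)$.

In (b), let $\xi$ be the least positive non-residue modulo $p$. Then $f(\xi)$ is a square, so $O_p\subset\cL_p(\lambda)$. If $\ord_p\lambda$ is odd, $\lambda$ supplies a ramified class. Suppose that $\ord_p\lambda$ is even and $\ord_p\xi$ is odd. Then $f(\xi)$ has odd valuation unless $0<\ord_p\xi<\ord_p\lambda$, and in that range it has the class of $-1$. This gives (b).

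In (c), either $\xi\equiv1\pmod p$ or $(\xi-1)(\xi-\lambda)$ is a nonzero square. In both cases $\kappa$ is trivial. In (e), $f(\xi)$ is a square whenever $\ord_p\xi=-1$, so both ramified classes occur.
\end{proof}

\subsection{Minimal fibres}
For $\lambda\in\Q\setminus\{0,1\}$, the groups $\cL_w(\lambda)$ form a structure $\cL(\lambda)$.

\begin{definition}
A regular pair $(k,t)\in\Q^2$ is \textit{minimal} if $S(\cL(\lambda))$ has dimension $2$ and contains $\eta$, and $S^\perp(\cL(\lambda))$ has dimension $1$.
\end{definition}

\begin{proposition}\label{prop:min}
If $(k,t)$ is minimal, then the fibre $z=t$ has properties (1) and (2) of Theorem \ref{thm:gen}.
\end{proposition}

\begin{proof}
The fibre is everywhere locally soluble because $\eta\in S$. Let $E=E_\lambda$, let $\phi:E\to E'$ be the isogeny with kernel $\langle(0,0)\rangle$, and let $\hat\phi$ be its dual. Then $S$ is the $\hat\phi$-Selmer group, and $S^\perp$ is the $\phi$-Selmer group by local duality. Since $E[2]$ is rational, there is an exact sequence
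$$0\longrightarrow S^\perp\longrightarrow\Sel_2(E)\longrightarrow S.$$
So $\dim\Sel_2(E)$ is $2$ or $3$.

Suppose that it is $2$. Then $\Sh(E)[2^\infty]=0$, and $\kappa(E(\Q))$ has dimension $1$. Hence
$$\Sh(E')[2^\infty]=\Sh(E')[\hat\phi]=S/\kappa(E(\Q))$$
has order $2$. This is impossible, because the Cassels--Tate pairing on $\Sh$ modulo its divisible part is alternating and non-degenerate \cite{Cas62}.

Thus $\Sel_2(E)$ has dimension $3$ and surjects onto $S$. The same pairing shows that $\dim\Sel_2(E)-2$ exceeds the $2^\infty$-Selmer corank by a non-negative even number. The corank is therefore $1$. It is an isogeny invariant, so (1) holds.

By Theorem \ref{thm:conv}, $E(\Q)$ has rank one, and so $E(\Q)/2E(\Q)=\Sel_2(E)$. Hence $\kappa^{-1}(\eta)$ is an infinite subset of $E(\Q)$, and Lemma \ref{lem:fibre} gives (2).
\end{proof}

\section{The Hasse principle}
Call $k\in\Q$ \textit{exceptional} if $U_k$ is locally soluble but $(k,t)$ is minimal for fewer than $\log H(k)$ values of $t$. By Proposition \ref{prop:min}, Theorem \ref{thm:gen} follows once we show that the exceptional $k$ have density zero.

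Fix a large number $p_0>10g$. We require that no prime $p>p_0$ divides $abd(ad-b^2)\operatorname{disc}(AB)$. We also require that, for such $p$, the Legendre symbols of $A(t)$ and $B(t)$ take all four pairs of signs as $t$ runs over $\mathbb{F}_p$. This holds for large $p_0$ by Weil's bound.

The $k$ whose denominator is divisible by $p^2$ for some $p>p_0$ have upper density $O(1/p_0)$. Since $p_0$ is arbitrarily large, we may discard them.

\subsection{Choice of local points}
Rational numbers ordered by height are equidistributed in $\Omega=\prod_w\Pbb^1(\Q_w)$ for a product probability measure. Its factor at $p$ gives equal mass to the residue discs of any given level. It is enough to show that almost every $(k_w)\in\Omega$ has a neighbourhood in which the exceptional $k$ have density zero. Indeed, finitely many such neighbourhoods then cover a set of measure as close to $1$ as we wish.

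By Section 2.1, we need only consider points $(k_w)$ such that, for all $w$, $k_w\neq\infty$ and $U_{k_w}$ has a smooth $\Q_w$-point.

\begin{proposition}\label{prop:local}
For almost every such $(k_w)$, there are a finite set $\Sigma$, containing $\infty$ and all primes up to $p_0$, and regular pairs $(k_w,t_w)$ for $w\in\Sigma$, such that:
\begin{enumerate}
\item[(1)] $\eta(t_w)\in\cL_w(\lambda(k_w,t_w))$ for all $w\in\Sigma$;
\item[(2)] the structure $\cL^0$ given by these groups on $\Sigma$, and by $O_p$ elsewhere, has trivial $S$ and $S^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a large prime $r$, consider two conditions on $k_r\in\Z_r$:
\begin{enumerate}
\item[(I)] $k_r\equiv C(t)\pmod r$ for some $t\in\mathbb{F}_r$ with $A(t)B(t)C'(t)\neq0$;
\item[(II)] $k_r\equiv R(t)\pmod r$ for some $t\in\mathbb{F}_r$ such that $-A(t)B(t)$ is a nonzero square.
\end{enumerate}
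In both cases there are at least $r/3$ available values of $t$, by Weil's bound in case (II). The fibres of $C$ and $R$ have at most $2g$ elements. So each condition has probability bounded below. By the Borel--Cantelli lemma, we may assume that for every non-square $h\in\Q^\times$, each condition holds at infinitely many $r$ with $\leg hr=-1$.

In case (I), we can lift $t$ to $t_r\in\Z_r$ with $\ord_r\lambda=1$. Then $\cL_r(\lambda)=H_r$. In case (II), we can lift $t$ to $t_r$ with $0<\ord_r(1-\lambda)<\infty$. Then $\cL_r(\lambda)=\{1\}$ and $\eta(t_r)$ is a square. In both cases (1) holds at $r$.

Start with $\Sigma=\{\infty\}\cup\{p\le p_0\}$. For $w\in\Sigma$, let $t_w$ be the $z$-coordinate of a general $\Q_w$-point. Then (1) holds by Lemma \ref{lem:fibre}. If $S^\perp$ contains some $h\neq1$, add to $\Sigma$ a prime of type (I) at which $h$ is a non-square. If $S$ contains some $h\neq1$, add such a prime of type (II). By Lemma \ref{lem:moves}, each step lowers $\dim S+\dim S^\perp$, so the process ends with (2).
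\end{proof}

Fix these data. All implied constants may now depend on them. For $w\in\Sigma$, choose small compact intervals or discs $\mathcal{K}_w$ around $k_w$ and $\mathcal{N}_w$ around $t_w$. On $\mathcal{K}_w\times\mathcal{N}_w$ we require that $(k,t)$ is regular and that $\cL_w(\lambda)$ is constant. We also require that $A(t)$, $B(t)$, $C(t)-k$ and $R(t)-k$ have constant square classes and, for finite $w$, constant valuations.

Write $k=m/n$ in lowest terms, with $n>0$. After splitting into residue classes and exhausting a cone by rectangles, it suffices to treat one box
$$\cB=\{(m,n)\in\Z^2\cap(MI_1\times MI_2):\ (m,n)\equiv(m_0,n_0)\ (\mathrm{mod}\ N)\}.$$
Here $I_1\subset[-1,1]$ and $I_2\subset(0,1]$ are fixed compact intervals, and $N$ is a fixed product of powers of the primes in $\Sigma$. On $\cB$ we have $m/n\in\mathcal{K}_w$ for $w\in\Sigma$, and $\ord_pn$ is constant for $p\in\Sigma$. We must show that only $o(M^2)$ coprime pairs in $\cB$ give an exceptional $k$ that has not been discarded.

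\subsection{Typical denominators}
Let $\theta\le1/10$ be a small positive constant depending only on $g$, to be fixed in Lemma \ref{lem:sieve}. For a fixed $\tau\ge100/\theta$, put
$$T=(\log M)^\tau,\qquad Y=T^\theta\ge(\log M)^{100},\qquad L=T^{5g},\qquad Z=L^3.$$
The \textit{$Z$-smooth part} of $n$ is its largest divisor composed of primes up to $Z$.

\begin{lemma}\label{lem:gap}
For every $\varepsilon>0$ there is a finite set of exponents $\tau$ with the following property. For large $M$, all but $\varepsilon M$ integers $n\le M$ have $Z$-smooth part at most $Y^{1/10}$ for at least one of these exponents.
\end{lemma}

\begin{proof}
Let $\rho>0$ be small and $j_0=\lceil\rho^{-2}\rceil$. Put $\tau_j=100\theta^{-1}\rho^{-j}$ for $0\le j\le j_0$, with corresponding parameters $Y_j$ and $Z_j$. Consider the events ``$n$ has no prime factor in $(Z_{j-1},Z_j]$'' for $1\le j\le j_0$. By the fundamental lemma, they are asymptotically independent, each of probability $\rho$.

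We have $Y_j^{1/10}=Z_{j-1}^{\theta/(150g\rho)}$. By \cite[Theorem 07]{HT88}, the $Z_{j-1}$-smooth part of $n$ exceeds this with probability $O(e^{-c/\rho})$, for some $c=c(g)>0$. So the proportion of exceptions is at most $(1-\rho)^{j_0}+O(j_0e^{-c/\rho})+o(1)$. This is less than $\varepsilon$ for small $\rho$.
\end{proof}

We may therefore fix $\tau$ and consider only denominators
\begin{equation}\label{eq:n}
n=n_\Sigma n_1n_2,\qquad n_1\le Y^{1/10},\qquad p\mid n_2\Rightarrow p>Z,\qquad 2^{\omega(n)}\le\log M,
\end{equation}
where $n_\Sigma$ is composed of primes in $\Sigma$, and $n_1n_2$ is squarefree and prime to $\Sigma$. The last inequality fails for only $o(M)$ integers, by the Hardy--Ramanujan theorem.

We next choose the candidate fibres. Fix $N_0$, composed of primes in $\Sigma$, with $N_0\mathcal{N}_p\subset\Z_p$ for $p\in\Sigma$. Choose a prime $\pi\in[T,2T]$, and put
$$v=N_0\pi,\qquad \cT=\{u\in\Z:\ u/v\in\mathcal{N}_w\text{ for all }w\in\Sigma\}.$$
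Then $\cT$ is an arithmetic progression with $\asymp T$ terms, each of size $O(T)$. Its difference is fixed and composed of primes in $\Sigma$. For $u\in\cT$ and $t=u/v$, define the integers $\alpha=v^gA(t)$, $\beta=v^gB(t)$, $\gamma=v^gC(t)$, and the linear forms
$$G_u=\gamma n-v^gm,\qquad D_u=\beta^2n-\alpha G_u.$$
The class of $\eta$ is $-\alpha\beta$, and
\begin{equation}\label{eq:lambda}
\lambda=\frac{\alpha G_u}{\beta^2n},\qquad 1-\lambda=\frac{D_u}{\beta^2n}.
\end{equation}
On $\cB$ we have $G_u=c_1G_u^*$ and $D_u=c_2D_u^*$. Here $c_1,c_2$ are fixed nonzero integers composed of primes in $\Sigma$, and $G_u^*\asymp MT^g$ and $D_u^*\asymp MT^{2g}$ are positive integers prime to $\Sigma$.

For $f\in\{\alpha,\beta,\alpha\beta\}$ and $0<|h|\le T^{2g+1}$ we have
\begin{equation}\label{eq:squares}
\#\{u\in\cT:\ hf(u)\text{ is a square}\}\ll T^{1/2}\log T.
\end{equation}
Indeed, by Weil's bound such $u$ avoid at least a third of the residue classes modulo every large prime $r\le T^{1/2}$ not dividing $h$. The large sieve then gives \eqref{eq:squares}.

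Let $\cP$ be the set of primes in $(L,2L]$. Call a nonzero integer $h$ \textit{biased} if
$$\Big|\sum_{\ell\in\cP}\leg h\ell\Big|>\frac{|\cP|}{\log L}.$$
Since $T^{4g+2}\le L$, the large sieve for characters shows that there are $O((\log L)^3)$ biased squarefree $h$ with $|h|\le T^{2g+1}$. Let $\mathcal{E}$ be the set of their prime factors exceeding $Y$. Then $|\mathcal{E}|\ll(\log L)^3$.

\begin{lemma}\label{lem:typical}
All but $o(M)$ of the integers $n\le M$ of the form \eqref{eq:n} have the following properties.
\begin{enumerate}
\item[(1)] If $e\mid n_2$, $e>1$ and $0<|h|\le T^{2g+1}$, then $he$ is not biased.
\item[(2)] If $e_1,e_2$ divide $n_2$ and are not both $1$, then for all $j\le T^{1/50}$ and all $u_0$,
$$\Big|\sum_{u\in\cT,\ u\equiv u_0\ (\mathrm{mod}\ j)}\leg{\alpha}{e_1}\leg{\beta}{e_2}\Big|\le T^{9/10}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V\ge Z$. Expanding the square and summing over complete periods gives
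$$\sum_{V<e\le2V}\Big|\sum_{\ell\in\cP}\leg{he}{\ell}\Big|^2\ll V|\cP|+L^2|\cP|^2\ll V|\cP|.$$
So for a given $h$, the integer $he$ is biased for $O(V(\log L)^3/L)$ values $e\in(V,2V]$. Allowing all $h$, there are $O(V/T)$ such $e$. Summing over dyadic $V$, we see that (1) fails for $O(MT^{-1}\log M)$ integers $n$.

In (2), write the summand as $\leg{\alpha}{e_1'}\leg{\beta}{e_2'}\leg{\alpha\beta}{e_3'}$, where $e_1'e_2'e_3'$ divides $n_2$. One of these three moduli, say $e$, exceeds $Z$. Let $f$ be the corresponding numerator, and fix the other two moduli. The sum of $\leg{f(u)f(u')}{e}$ over odd $e\in(V,2V]$ is $O(T^{4g})$ unless $f(u)f(u')$ is a square. By \eqref{eq:squares}, the square of the sum in (2), summed over these $e$, is
$$\ll VT^{3/2}\log T+T^{4g+2}\ll VT^{3/2}\log T.$$
There are at most $T^{1/25}$ residue classes to consider. Hence the bound in (2) fails for $O(VT^{-1/4})$ values $e\in(V,2V]$. Summing $M/(e_1'e_2'e_3')$ over the offending triples gives $O(MT^{-1/4}(\log M)^3)=o(M)$.
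\end{proof}

We call $n$ \textit{typical} if it has the form \eqref{eq:n} and satisfies both parts of Lemma \ref{lem:typical}.

\subsection{A criterion for minimality}
Let $n$ be typical. Starting from $\cL^0$, apply Lemma \ref{lem:moves}(iii) at each prime $p\mid n_1n_2$ in turn. This gives ramified classes $\lambda_p$ and a structure $\cL^n$ with trivial $S$ and $S^\perp$. They do not depend on $m$.

\begin{definition}
An element $u\in\cT$ is \textit{admissible} for $n$ if:
\begin{enumerate}
\item[(A1)] $\pi\nmid u$, $C(t)R(t)\neq0$, and $-\alpha\beta$ is not a square;
\item[(A2)] every prime factor of $\alpha\beta$ outside $\Sigma$ exceeds $Y$ and is not in $\mathcal{E}$;
\item[(A3)] $\leg{-\alpha\beta}{p}=1$ for all $p\mid n_1n_2$.
\end{enumerate}
\end{definition}

Let $u$ be admissible, and let $q\notin\Sigma$ divide $\alpha\beta$. Then $Y<q<L$, so $q\nmid n$. Also $q\neq\pi$, and $q$ divides only one of $\alpha$ and $\beta$. There are at most $3g/\theta$ such primes.

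Define $\cL^{n,u}$ from $\cL^n$ by replacing $O_q$ with $H_q$ at each of these primes, except those $q\equiv3\pmod4$ that divide $\alpha$ to an even power. Let $s$ be the number of modified primes. The group $S^\perp(\cL^{n,u})$ is trivial, so $S(\cL^{n,u})$ has dimension $s$ by \eqref{eq:euler}. It contains $\eta\neq1$, by Proposition \ref{prop:local}(1), (A1) and (A3).

We claim that no nontrivial element of $S(\cL^{n,u})$ is biased. Such an element is represented by a squarefree integer $he$, with $e\mid n_2$ and $|h|\le T^{2g+1}$. If $e>1$, Lemma \ref{lem:typical}(1) applies. Suppose that $e=1$. Since $S(\cL^n)$ is trivial, $h$ is divisible by a modified prime. So $h$ is not biased, by (A2).

By orthogonality, every character of $S(\cL^{n,u})$ is therefore equal to $\leg{\cdot}{\ell}$ for at least $2^{-s-1}|\cP|$ primes $\ell\in\cP$. Choose a basis $\chi_1,\dots,\chi_{s-1}$ of the characters that are trivial on $\eta$. Let $\cD_{n,u}$ be the set of products $\ell_1\cdots\ell_{s-1}$ with $\ell_i\in\cP$ and $\leg{\cdot}{\ell_i}=\chi_i$. For $s=1$ this set is $\{1\}$. In all cases
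\begin{equation}\label{eq:D}
|\cD_{n,u}|\gg(L/\log L)^{s-1}.
\end{equation}

\begin{proposition}\label{prop:crit}
Let $(m,n)\in\cB$ be a coprime pair with $n$ typical, and let $u$ be admissible for $n$. Suppose that:
\begin{enumerate}
\item[(1)] $-\alpha v^gmn$ has class $\lambda_p$ in $H_p$ for every $p\mid n_1n_2$;
\item[(2)] $\leg{-\alpha nG_u}{q}=1$ for every $q\mid\beta$ with $q\notin\Sigma$;
\item[(3)] $G_u^*=P$ and $D_u^*=\delta P'$, where $P,P'$ are primes and $\delta\in\cD_{n,u}$.
\end{enumerate}
Then $(m/n,u/v)$ is minimal.
\end{proposition}

\begin{proof}
For $p\mid n_1n_2$ we have $G_u\equiv-v^gm$ and $D_u\equiv\alpha v^gm$ modulo $p$, and both are nonzero. So $P$ and $P'$ do not divide $n$. They exceed $M^{1/2}$, so they do not divide $\alpha\beta\delta$. They are distinct, since a common factor of $G_u$ and $D_u$ divides $\beta^2n$.

We now read off $\cL(\lambda)$ from \eqref{eq:lambda} and Lemma \ref{lem:local}. On $\Sigma$ it agrees with $\cL^0$. At $p\mid n_1n_2$ it is $\langle\lambda_p\rangle$, by (1) and case (d). At the primes outside $\Sigma$ dividing $\alpha$ or $\beta$ it agrees with $\cL^{n,u}$, by case (b), and by (2) and case (e). It is $H_P$ at $P$, and $\{1\}$ at the primes dividing $\delta P'$. At every other prime it is $O_p$.

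Pass from $\cL^{n,u}$ to $\cL(\lambda)$ in three steps, using \eqref{eq:euler} each time. First impose the conditions at the primes dividing $\delta$. Then $S=\langle\eta\rangle$, and $S^\perp$ is trivial. Next relax the condition at $P$. Then $S^\perp$ is still trivial, so $S$ has dimension $2$, and it contains $\eta$.

Finally impose the condition at $P'$. Now $\dim S=\dim S^\perp+1$, and $S^\perp$ contains $1-\lambda$, which is ramified at $P'$. Hence $\dim S\ge2$. So the last step has not changed $S$, and $\dim S^\perp=1$.
\end{proof}

\subsection{Counting the minimal fibres}
Let $n$ be typical. For a vector of signs $\epsilon=(\epsilon_p)_{p\mid n_1n_2}$, let $\cT(n,\epsilon)$ be the set of admissible $u$ with $\leg\alpha p=\epsilon_p$ for all $p\mid n_1n_2$. Condition (1) of Proposition \ref{prop:crit} says that $u\in\cT(n,\epsilon)$ for one particular vector $\epsilon=\epsilon(m,n)$.

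\begin{lemma}\label{lem:sieve}
Let $\theta$ be small enough in terms of $g$. Let $(m,n)\in\cB$ be coprime with $n$ typical, and let $\epsilon$ be any vector of signs. Then there are
$$\gg TY^{-1/10}(\log M)^{-3}$$
elements $u\in\cT(n,\epsilon)$ such that $G_u^*D_u^*$ has no prime factor up to $Y$.
\end{lemma}

\begin{proof}
By the choice of $p_0$, there is a class $u_1$ modulo $n_1$ on which $\leg\alpha p=\leg{-\beta}p=\epsilon_p$ for all $p\mid n_1$. On this class the polynomial $\Pi(u)=\alpha\beta G_uD_u$ is prime to $n_1$. Give each $u\in\cT$ in this class the weight
$$\prod_{p\mid n_2}\Big(1+\epsilon_p\leg\alpha p\Big)\Big(1+\epsilon_p\leg{-\beta}p\Big).$$
The primes dividing $n_2$ exceed $|\alpha\beta|$. So the weight is $4^{\omega(n_2)}$ if all the symbols have the required values, and $0$ otherwise.

We sift $\Pi(u)$ by the primes $r\le Y$ with $r\notin\Sigma$ and $r\nmid n_1$. The polynomial $\Pi$ has degree $5g$ and leading coefficient $abd(b^2-ad)n^2$. Hence it has $\varrho(r)\le5g<r/2$ roots modulo $r$. Let $j\le T^{1/100}$ be a squarefree product of such primes. Expanding the weight and using Lemma \ref{lem:typical}(2), we find that the $u$ with $j\mid\Pi(u)$ have total weight
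$$\frac{\varrho(j)}{j}\cdot\frac{|\cT|}{n_1}+O\big(j\,4^{\omega(n)}T^{9/10}\big).$$
These errors sum to $O(T^{0.92}(\log M)^2)$. For small $\theta$, the fundamental lemma in dimension $5g$ shows that the sifted set has weight $\gg Tn_1^{-1}(\log T)^{-5g}$.

Divide by $4^{\omega(n_2)}\le(\log M)^2$. It remains to remove the $u$ that violate (A1), and those for which a prime of $\mathcal{E}$ divides $\alpha\beta$. By \eqref{eq:squares}, their number is
$$O\big(T^{1/2}\log T+TY^{-1}(\log L)^3\big),$$
which is negligible.
\end{proof}

For $(m,n)\in\cB$ and $u\in\cT$, put
$$J_u=\prod_{q\mid\beta,\ q\notin\Sigma}\Big(1+\leg{-\alpha nG_u}{q}\Big),\qquad \Phi_{u,\delta}=\delta\,J_u\,\vartheta(G_u^*)\,\vartheta(D_u^*/\delta).$$
If $n$ is typical and $u$ is admissible for $n$, put
$$\Phi_u=\frac1{|\cD_{n,u}|}\sum_{\delta\in\cD_{n,u}}\Phi_{u,\delta},\qquad \Psi_u=\Lambda_Y(G_u^*)\Lambda_Y(D_u^*).$$
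If $\Phi_u\neq0$, then conditions (2) and (3) of Proposition \ref{prop:crit} hold. Only one $\delta$ can contribute, namely the $2L$-smooth part of $D_u^*$. So \eqref{eq:D} gives
\begin{equation}\label{eq:sup}
0\le\Phi_u,\Psi_u\ll(\log M)^3.
\end{equation}

\begin{proposition}\label{prop:var}
We have
$$\sum_{\substack{(m,n)\in\cB\\ n\ \mathrm{typical}}}\ \sum_\epsilon\Big(\sum_{u\in\cT(n,\epsilon)}(\Phi_u-\Psi_u)\Big)^2\ll\frac{M^2T^2(\log M)^6}{Y},$$
where $m$ and $n$ are not required to be coprime.
\end{proposition}

\begin{proof}
For a given $n$, the sets $\cT(n,\epsilon)$ are disjoint and do not depend on $m$. So the left-hand side is at most
\begin{equation}\label{eq:pairs}
\sum_{u,u'}\sum_n\Big|\sum_m(\Phi_u-\Psi_u)(\Phi_{u'}-\Psi_{u'})\Big|.
\end{equation}
Here $u,u'$ satisfy (A1) and (A2), and $n$ runs over the typical integers for which both are admissible. We write $\alpha',\beta'$ for the values attached to $u'$.

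Call $(u,u')$ \textit{generic} if $G_u,D_u,G_{u'},D_{u'}$ are pairwise non-proportional, and $\beta,\beta'$ have no common prime factor outside $\Sigma$. The forms $G_u$ and $D_u$ vanish at $m/n=C(t)$ and $m/n=R(t)$. These two values are distinct, and $C$ and $R$ are nonconstant. So for a given $u$, the first condition excludes $O(1)$ values of $u'$. By (A2), the second excludes $O(T/Y)$ values. By \eqref{eq:sup}, the non-generic pairs contribute an acceptable amount. We now fix a generic pair.

\medskip
\textit{Step 1: replacing primes by their model.} Take $X=M(\log M)^{\nu_0}$ with $\nu_0$ large, and $Q$ as in \eqref{eq:leng}. Let $\Phi^\sharp_{u,\delta}$ and $\Phi^\sharp_u$ be obtained by replacing $\vartheta$ with $\Lambda_Q$.

We make this replacement one factor at a time in $\Phi_{u,\delta}\Phi_{u',\delta'}$, $\Phi_{u,\delta}\Psi_{u'}$ and $\Psi_u\Phi_{u',\delta'}$. Lemma \ref{lem:GT} applies at each stage. Indeed, none of the four forms is proportional to $n$, and none is proportional to $m$ by (A1). The factors $J_u,J_{u'}$ and the congruence modulo $N$ are bounded and periodic, with period $N|\beta\beta'|$.

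The integers $\delta,\delta'$ are at most $(2L)^{3g/\theta}$, which is a fixed power of $\log M$. So we can sum the errors over all their possible values, and the dependence of $\cD_{n,u}$ on $n$ does no harm. For every $\nu$, replacing $\Phi$ by $\Phi^\sharp$ thus changes the contribution of $(u,u')$ to \eqref{eq:pairs} by $O_\nu(M^2(\log M)^{-\nu})$.

\medskip
\textit{Step 2: local densities.} Fix $n$, $\delta\in\cD_{n,u}$ and $\delta'\in\cD_{n,u'}$. As a function of $m\equiv m_0\pmod N$, each of
$$\Phi^\sharp_{u,\delta}\Phi^\sharp_{u',\delta'},\qquad\Phi^\sharp_{u,\delta}\Psi_{u'},\qquad\Psi_u\Phi^\sharp_{u',\delta'},\qquad\Psi_u\Psi_{u'}$$
is a product, over the primes $r<Q$, of functions of $m$ modulo $r^2$. The factors with $r\in\Sigma$ are constant. Let $\sigma_r$ be the mean of the factor at $r$.

For $r\notin\Sigma$, each of the four forms vanishes on at most one class of $m$ modulo $r$. For $G_u$ and $D_u$ this is clear when $r\nmid\pi\alpha$. If $r\mid\alpha$, then $G_u$ is nonconstant modulo $r$ and $D_u\equiv\beta^2n\not\equiv0$. If $r=\pi$, then $G_u\equiv du^gn$ and $D_u\equiv(b^2-ad)u^{2g}n$ are nonzero.

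Split into classes modulo $N(\beta\beta'\delta\delta')^2$, and apply the fundamental lemma in dimension $4$ with level $M^{1/2}$. The sum over $m$ of each of the four products is
$$\frac{M|I_1|}{N}\prod_{r<Q}\sigma_r+O_\nu\big(M(\log M)^{-\nu}\big).$$
For $r<Y$, the number $\sigma_r$ is the same for all four products and does not depend on $\delta,\delta'$. Moreover $\prod_{r<Y}\sigma_r\ll(\log Y)^4$.

Let $\Delta$ be the product of the six determinants of pairs of forms. Each determinant is a nonzero integer of size $O(T^{4g})$. For $Y\le r<Q$ there are three cases.
\begin{itemize}
\item Suppose $r\nmid nv\alpha\beta\alpha'\beta'\delta\delta'\Delta$. The forms vanish on distinct classes, so $\sigma_r=(1-j/r)(1-1/r)^{-j}$ with $j\le4$. This is $1+O(r^{-2})$. Only $O(\log M)$ primes are not of this kind.
\item Suppose $r$ is one of the remaining primes and $r\nmid\delta\delta'$. By genericity, at most one of $J_u,J_{u'}$ has a factor at $r$, and that factor has mean $1$. Only $O(1)$ classes are sifted out. So $\sigma_r=1+O(1/r)$.
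\item Suppose $r\mid\delta$; the case $r\mid\delta'$ is symmetric. Then $L<r\le2L$, so $r\nmid nv\alpha\beta\alpha'\beta'\Delta$. The form $D_u$ vanishes on exactly one class, and the other three forms are nonzero there. The factor $r$ of $\delta$ compensates for the density of this class. So $\sigma_r=1+O(1/r)$, except that $\sigma_r=0$ for the first product when $r$ also divides $\delta'$.
\end{itemize}
The pairs $(\delta,\delta')$ with a common factor form a proportion $O(1/|\cP|)$ of all pairs. After averaging over $\delta$ and $\delta'$, each of the four sums is therefore
$$\frac{M|I_1|}{N}\prod_{r<Y}\sigma_r+O\big(MY^{-1}(\log M)^2\big).$$
The main terms cancel in \eqref{eq:pairs}. Summing over $n$, $u$ and $u'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $(m,n)\in\cB$ be coprime with $n$ typical, and let $\epsilon=\epsilon(m,n)$. By Lemma \ref{lem:sieve},
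$$\sum_{u\in\cT(n,\epsilon)}\Psi_u\gg TY^{-1/10}(\log M)^{-3}.$$
By Proposition \ref{prop:var}, a lower bound of the same order holds with $\Phi_u$ in place of $\Psi_u$, except for
$$O\big(M^2Y^{-4/5}(\log M)^{12}\big)=o(M^2)$$
pairs $(m,n)$. For the other pairs, \eqref{eq:sup} shows that $\Phi_u\neq0$ for $\gg TY^{-1/10}(\log M)^{-6}$ elements $u\in\cT(n,\epsilon)$. This is more than $\log M$. Each such $u$ gives a minimal pair by Proposition \ref{prop:crit}, so $m/n$ is not exceptional. Together with Lemmas \ref{lem:gap} and \ref{lem:typical}, this proves the estimate required at the end of Section 4.1.
\end{proof}

\section{Consequences and further remarks}

\subsection{Zariski density and the Hilbert property}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The three curves at infinity on $W_k$ are copies of
$$ax^2y^2+b(x^2+y^2)+d=0$$
in $\Pbb^1\times\Pbb^1$. This curve is smooth of genus one. So $W_k$ is a smooth K3 surface unless $k$ is one of the finitely many critical values of $F$.

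For $p\nmid2abd(ad-b^2)$, the curve at infinity has good reduction and hence a $\Q_p$-point. At each remaining place $w$, the values of $F$ on $\Q_w^3$ contain a nonempty open set. So $W_k(\mathbf{A}_\Q)\neq\emptyset$ for a positive proportion of $k$.

By symmetry, Lemma \ref{lem:fibre} also applies to the fibration by $x$. Regard $k=F$ as a function on $\Abb^3$. Consider the points whose $x$-fibre is not regular, or whose image on the corresponding curve $E_\lambda$ has order at most $12$. They lie on a fixed surface $\mathcal{Z}\subset\Abb^3$. By Mazur's theorem \cite{Maz77}, a rational point outside $\mathcal{Z}$ has image of infinite order. The odd multiples of this image lift to the fibre, so the $x$-fibre through such a point has infinitely many rational points.

For all but finitely many $k$, the intersection $U_k\cap\mathcal{Z}$ has dimension at most one, and at most $6\deg\mathcal{Z}$ components. By Theorem \ref{thm:gen}, for almost all locally soluble $U_k$ there is then a fibre $z=t$ that is not contained in $\mathcal{Z}$ and has infinitely many rational points. These points lie on infinitely many $x$-fibres with infinitely many rational points each. Hence $W_k(\Q)$ is Zariski dense.

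Demeio \cite{Dem18} proves that a smooth projective surface with several genus one fibrations and Zariski dense rational points has a non-thin set of rational points, provided that the complement of the curves contracted by all the fibrations is simply connected. Here no curve is contracted by all three coordinate projections, and $W_k$ is simply connected. So $W_k(\Q)$ is not thin.
\end{proof}

\subsection{Rational points in the three families}

\begin{proof}[Proof of Theorem \ref{thm:three}]
For $F_3$ we have $ad-b^2=-32$, and $(\infty,\infty,1/2)\in W_k(\Q)$ for every $k$. So Theorem \ref{thm:main} applies.

For $F_1$ and $F_2$, Lemma \ref{lem:fibre} is still valid, and $\eta$ is a square. It is therefore enough to find infinitely many $t\in\Q$ for which $E_\lambda$ has positive rank. Let $k$ be a nonzero integer.

For $F_1$ we have $\lambda=4t^2(k-t^2)$. Taking $\xi=4kt^2$ gives
$$\xi(\xi-1)(\xi-\lambda)=16t^6(4k^2t^2-k).$$
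This defines a section over the rational conic $s^2=4k^2t^2-k$. At $t^2=1/(4k)$ the section has order $2$, and there $\lambda=1-1/(4k^2)\neq0,1$.

For $F_2$ we have $\lambda=4(t^2-k)/(4t^2-1)$. Taking $\xi=(2t+1)/(2t-1)$ gives
$$\xi(\xi-1)(\xi-\lambda)=\frac{2(4t+4k+1)}{(2t-1)^3}.$$
This defines a section over the rational conic $s^2=2(2t-1)(4t+4k+1)$. At $t=-k-1/4$ the section has order $2$, and there $\lambda=(4k-1)/(4k+3)\neq0,1$.

Specialisation to a smooth fibre is injective on torsion, and neither section is itself killed by $2$. So both have infinite order. By Mazur's theorem, their values have infinite order at all but finitely many rational points of the conic.
\end{proof}

\begin{remark}
Two cases remain open. First, Lemma \ref{lem:GT} needs the average over the denominator of $k$. So we prove nothing about $F_3=k$ for integers $k$, and in particular nothing for the special values considered in \cite{Dao23}. Second, we do not treat Markoff-type equations with a term $cxyz$. The Jacobians of their fibres in general carry a point of infinite order, and the same strategy would require a converse theorem in corank two.
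\end{remark}

\end{document}
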